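\documentclass[12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pl}{Pl}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\hG}{\widehat G}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
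\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\mathsf T}
\newcommand{\e}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\pH}{{}^p\!H}

\title[Katz--Sarnak for ramified families]{On the Katz--Sarnak conjecture for ramified automorphic families over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the distribution of the zeros of the Langlands $L$-functions $L(s,\pi,r)$, in the limit of a large constant field of odd characteristic. Here $\pi$ runs through the cusp forms of a fixed large level, with a supercuspidal condition at one place. The zeros follow the unitary, symplectic or orthogonal law predicted by Katz and Sarnak. The curve, the split semisimple group and the representation $r$ are arbitrary, and wild ramification of any depth is allowed. The monodromy group comes from a tensor category of perverse sheaves on the square of the moduli stack of bundles.
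\end{abstract}

\maketitle
\tableofcontents

\section{Main result}

Fix a smooth projective geometrically connected curve $X$ of genus $g$ over $k=\mathbb F_q$, of characteristic $p$. Put $k_n=\mathbb F_{q^n}$ and $F_n=k_n(X)$. Katz and Sarnak predict that the zeros in a family of $L$-functions behave like the eigenvalues of a random element of a compact classical group. They prove this as $n\to\infty$ for many families parametrized by a variety \cite{KS}. Sarnak, Shin and Templier \cite{SST} extend the prediction to \emph{harmonic} families, which consist of all the cusp forms on a group that satisfy given local conditions. A harmonic family comes with no parameter variety, so Deligne's equidistribution theorem does not apply to it.

We prove the large finite field form of the prediction for the harmonic families $\cV_n$ of Sawin and Templier \cite{ST}. These are families of cusp forms on $G(\mathbb A_{F_n})$, where $G$ is split semisimple over $k$. We recall them, and define their level, in \S\ref{sub:families}.

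To $\pi\in\cV_n$, V.~Lafforgue \cite{VL} attaches a Galois representation $\sigma_\pi$ with values in $\hG(\Ql)$. Call $\pi$ \emph{dense} if the geometric monodromy of $\sigma_\pi$ is Zariski dense in $\hG$. Let $r$ be a nontrivial irreducible representation of $\hG$, and let $L(s,\pi,r)$ be the $L$-function of $r\circ\sigma_\pi$. For dense $\pi$, the results of \cite{LL,WeilII} and Poincar\'e duality give
\[
L(s,\pi,r)=\det\bigl(1-q^{n(\frac12-s)}\Theta_{\pi,r}\bigr),
\]
where $\Theta_{\pi,r}$ is a conjugacy class in
\[
\K_r(N)=\begin{cases}
\mathrm U(N)&\text{if $r$ is not self-dual,}\\
\mathrm{USp}(N)&\text{if $r$ is orthogonal,}\\
\mathrm O(N)&\text{if $r$ is symplectic.}
\end{cases}
\]
The degree $N$ depends on $\pi$ and $r$.

\begin{theorem}\label{t:main}
Assume $p>2$. Let $R$ be a finite set of nontrivial irreducible representations of $\hG$, no two of them isomorphic or dual. There is an integer $m_0$, depending only on $G$, $g$ and $R$, such that the following holds for every datum of level at least $m_0$ that is geometrically supercuspidal at one place.
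\begin{enumerate}[(1)]
\item There are integers $(N_r)_{r\in R}$ with $|\cV_n^\natural|/|\cV_n|\to1$, where $\cV_n^\natural$ consists of the dense $\pi$ for which every $L(s,\pi,r)$ has degree $N_r$. The $N_r$ tend to infinity with the level.
\item Put $\K=\prod_{r\in R}\K_r(N_r)$. There are a closed subgroup $\K_0$ with $[\K,\K]\subset\K_0\subset\K$, and an element $h\in\K$, such that for every continuous class function $f$ on $\K$,
\[
\lim_{n\to\infty}\Bigl(\frac1{|\cV_n^\natural|}\sum_{\pi\in\cV_n^\natural}f\bigl((\Theta_{\pi,r})_{r\in R}\bigr)-\int_{\K_0}f(xh^n)\,dx\Bigr)=0 .
\]
\end{enumerate}
\end{theorem}

The quotient $\K/[\K,\K]$ records only the root numbers. Once these are given, the classes $\Theta_{\pi,r}$ are therefore independent and Haar distributed. In particular there is no restriction on the test functions used to count zeros.

\begin{corollary}\label{c:zeros}
For a proportion of $\pi\in\cV_n$ tending to $1$, and all $r\in R$, the zeros of $L(s,\pi,r)$ are simple, and $L(\frac12,\pi,r)\neq0$ unless $r$ is symplectic and the root number is $-1$.
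\end{corollary}

\begin{remark}
As in \cite{KS}, the constant field grows first. We prove nothing for a fixed constant field, and we do not determine the coset $\K_0h$, which governs the root numbers. The last step of the proof uses \cite{GT}, and hence the classification of finite simple groups.
\end{remark}

\subsection{Families and their level}\label{sub:families}
For an effective divisor $D$ on $X$, let $G\langle\cO_D\rangle$ be the Weil restriction of $G$ from $D$ to $k$. A \emph{datum} $(D,H,\cL)$ consists of $D$, a smooth connected subgroup $H\subset G\langle\cO_D\rangle$, and a rank one character sheaf $\cL$ on $H$. We require $H$ to be a product, over $x\in D$, of Weil restrictions of groups $H_x$ over the residue fields. The datum is \emph{geometrically supercuspidal} at $u\in D$ if, over $\bar k$, the sheaf $\cL$ is nontrivial on the identity component of the intersection of $H_u$ with every conjugate of the jet group of the unipotent radical of a proper parabolic \cite[\S3.2]{ST}.

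Let $\Bun_{G(D)}$ be the stack of $G$-bundles trivialized along $D$. Let $\cH_n$ be the space of functions on $\Bun_{G(D)}(k_n)$ that transform under $H(k_n)$ by the trace function $\chi_n$ of $\cL$. For a geometrically supercuspidal datum this is a finite-dimensional space of cusp forms. The family $\cV_n$ is the joint spectrum, with multiplicities, of the unramified Hecke operators on $\cH_n$.

We say that the datum has \emph{level at least $m$} if there are a divisor $0\le E\le D$ with $\deg E\ge m$, and a parabolic $\mathbf Q\subset G$ containing no simple factor of $G$, such that the image of $H$ in $G\langle\cO_E\rangle$ lies in $\mathbf Q\langle\cO_E\rangle$. For example, take $X=\mathbb P^1$, an epipelagic datum \cite[\S3.5]{ST} at infinity, and one of the level structures $\Gamma_0(\mathfrak n)$, $\Gamma_1(\mathfrak n)$, $\Gamma(\mathfrak n)$ for a polynomial $\mathfrak n$ of degree $m$.

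\subsection{Earlier work on harmonic families}
Over number fields, results on low-lying zeros require test functions with restricted Fourier support. See Iwaniec--Luo--Sarnak \cite{ILS} and Chandee--Li--Milinovich \cite{CLM} for $\GL(2)$, and Shin--Templier \cite{ShT} for general $G$ and $r$.

Over function fields, the closest results concern twists of a fixed $L$-function by a varying Dirichlet character. Equidistribution for these is due to Katz \cite{Ka12,Ka13}, Hall--Keating--Roditty-Gershon \cite{HKR}, Sawin \cite{Sa} and Forey--Fres\'an--Kowalski \cite{FFK}. These works either parametrize the characters by a variety, or use convolution on a commutative algebraic group. Neither is available for $\cV_n$. For the families $\cV_n$ themselves, \cite{ST} bounds traces of Hecke operators at fixed places, and does not treat $L$-functions.

\subsection{Outline of the proof}
We take two ideas from \cite{ST}. The supercuspidal condition makes the Hecke kernels pure and perverse. And an estimate with an unknown constant can be amplified, provided the constant does not depend on $n$.

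The trace formula computes only finitely many moments of $\tr\Theta_{\pi,r}$ (Section~\ref{s:moments}). By the moment method of Larsen and Katz \cite{Ka05}, this is enough once we know that the limiting measure comes from a group. So the problem is to construct the group.

Integrating the Hecke functor of $r$ over the curve gives a functor whose eigenvalue on a dense $\pi$ is nearly $\tr\Theta_{\pi,r}$. Its iterates are dominated by the forms that are not dense, whose $L$-functions can have poles. In Section~\ref{s:special} we separate the two kinds of forms at the level of sheaves. Every simple perverse sheaf is either \emph{ordinary}, with almost all the mass of its trace function on dense forms, or \emph{special}, with almost none. Amplification improves ``almost none'' to $O_A(q^{-nA})$ for every $A$. This lets us discard special sheaves, however large their weight.

In Section~\ref{s:tensor} we apply the integrated Hecke functors to the identity kernel and keep the ordinary part. We show that the result is a Tannakian category. The main point is the commutativity of the tensor product, which we prove by moving Hecke modifications along the curve until they cancel.

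Discarding negligible objects to obtain a Tannakian category is an idea of Gabber--Loeser \cite{GaL}, developed in \cite{Ka12,KW}. Integrated Hecke functors are the averaging functors of \cite{FGV}, and Gaitsgory \cite{Ga} proved their exactness on a quotient category for $\GL(n)$. To our recollection, an early preprint version of \cite{ST} suggested a tensor category of Hecke complexes as an approach to the distribution of Satake parameters.

\section{Preliminaries}

Fix $\ell\ne p$ and identify $\Ql$ with $\mathbb C$. Implied constants may depend on everything except $n$, $\pi$, and places of $F_n$ that are allowed to vary.

\subsection{Sheaves on stacks}
Let $Z$ be a stack of finite type over $k$ with affine stabilizers. We use the formalism of \cite{BBD,LO,Sun}. A \emph{complex} on $Z$ is a bounded mixed complex on $Z_{k_{n_0}}$ for some $n_0$. In statements about it, $n$ runs over the multiples of $n_0$. Morphisms, summands and simple objects are understood over $\bar k$. Pure perverse sheaves are semisimple. The \emph{constituents} of a complex are the simple subquotients of its perverse cohomology sheaves.

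Write $t_K$ for the trace function of $K$ on $Z(k_n)$. We measure it in the norm of $\langle f,f'\rangle=\sum_z f(z)\overline{f'(z)}/|\Aut z|$. By \cite[5.3.9]{BBD},
\begin{equation}\label{expand}
t_K=\sum\nolimits_P c_P(n)\,t_P,\qquad c_P(n)\ll q^{nw_P/2}.
\end{equation}
Here $P$ runs over the constituents of $K$, each normalized to have weight $0$ over its field of definition. The integer $w_P$ is the largest weight with which $P$ occurs in some $\pH^i(K)$, and $c_P(n)=0$ unless $P$ is defined over $k_n$.

\begin{lemma}\label{l:orth}
Let $P,P'$ be perverse and pure of weight $0$.
\begin{enumerate}[(i)]
\item We have $\langle t_P,t_{P'}\rangle=\tr(\Frob_{k_n}|\Hom(P',P))+O(q^{-n/2})$, and the eigenvalues have absolute value $1$. Hence $\limsup|\langle t_P,t_{P'}\rangle|=\dim\Hom(P',P)$.
\item If $K$ has weights $\le w$, then $\Hom(K,P[i])$ has Frobenius weights $\ge i-w$.
\item Let $P$ be simple, and suppose $t_{P'}=\e_nt_P+o(1)$ for orthogonal projectors $\e_n$ with $\e_nt_P\not\to0$. Then $P'\simeq P$, $t_{P'}=t_P$, and $t_P-\e_nt_P\to0$.
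\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the usual orthogonality relation; see \cite[\S2.6, \S9.2]{ST}. In (ii) the space is dual to $H_c^{-i}(Z_{\bar k},K\otimes DP)$, which has weights $\le w-i$ by \cite{Sun}.

In (iii), both $\|t_{P'}\|^2$ and $\langle t_{P'},t_P\rangle$ equal $\|\e_nt_P\|^2+o(1)$, whose upper limit lies in $(0,1]$. By (i), $P'$ is simple, so all three quantities tend to $1$. Thus $\Hom(P,P')$ is a line, and the powers of its Frobenius eigenvalue tend to $1$. That eigenvalue is therefore $1$.
\end{proof}

A morphism has \emph{weight zero} if it lies in the sum of the generalized eigenspaces of Frobenius for eigenvalues of absolute value $1$. Functors defined over $k$ preserve this property. By (ii), such a morphism to $P$ kills every perverse subsheaf of weights $<0$.

\subsection{Subgroups of the dual group}

\begin{lemma}\label{l:test}
There is a finite set $\mathcal W$ of nontrivial irreducible representations of $\hG$ such that every proper reductive subgroup fixes a nonzero vector in some $W\in\mathcal W$.
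\end{lemma}

\begin{proof}
Let $\hG_i$ be the simple adjoint quotients of $\hG$. By Jordan's theorem, irreducible representations of finite subgroups of $\hG_i$ have bounded dimension. Choose an irreducible representation $W_i$ of $\hG_i$ of larger dimension. Let $\mathcal W$ consist of the nontrivial constituents of $\End(\operatorname{Lie}\hG)$ and of the $\End(W_i)$.

Suppose a reductive subgroup has no invariants in these. Then it has the same subrepresentations in $\operatorname{Lie}\hG$ as $\hG$ does, so its Lie algebra is an ideal. It is irreducible on $W_i$, so its image in each $\hG_i$ is infinite. Hence it is $\hG$.
\end{proof}

\subsection{Conductors of Lafforgue parameters}
We need a bound for the ramification of $\sigma_\pi$ that is uniform in $n$. We obtain it from automorphisms of the local field, in the spirit of Kazhdan's close fields \cite{Kaz}. Let $\kappa$ be finite, $\mathfrak o=\kappa[[t]]$ and $\mathsf F=\kappa((t))$. Let $\alpha_j$ be the continuous $\kappa$-automorphism $t\mapsto t(1+t^j)$ of $\mathsf F$.

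\begin{lemma}\label{l:diff}
For $m,N\ge1$ there is an integer $B(N)\le2N(m+2)$ such that no $\omega=c\,(dt/t)^{\otimes N}$ with $c\in\mathsf F^\times$ satisfies $\alpha_j\omega/\omega\in1+t^{B(N)}\mathfrak o$ for both $j=m$ and $j=m+1$.
\end{lemma}

\begin{proof}
We have $\alpha_j\omega/\omega\equiv1+(\operatorname{val}(c)+Nj)t^j$ modulo $t^{j+1}$. So $B(N)=m+2$ works if $p\nmid N$.

If $p\mid N$, put $B'=pB(N/p)$ and $B(N)=B'+m+1$, and suppose that $\omega$ exists. Logarithmic differentiation gives $\alpha_j(dc/c)-dc/c\in t^{B(N)}\mathfrak o\,dt/t$. By the case $N=1$, this forces $dc/c\in t^{B'}\mathfrak o\,dt/t$. Hence $c\in c_1^p(1+t^{B'}\mathfrak o)$ for some $c_1$, and $c_1(dt/t)^{\otimes N/p}$ contradicts the choice of $B(N/p)$. Solving the recursion gives the stated bound.
\end{proof}

Put $U=X-\operatorname{supp}D$. For a representation $W$ of $\hG$, let $W_\pi$ be the lisse sheaf $W\circ\sigma_\pi$ on $U_{k_n}$. It is semisimple, and its Frobenius eigenvalues are given by the Satake parameters of $\pi$ \cite{VL}.

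\begin{proposition}\label{p:cond}
For $\pi\in\cV_n$ we have $\dim H^1_c(U_{\bar k},W_\pi)\ll1$.
\end{proposition}

\begin{proof}
By the Grothendieck--Ogg--Shafarevich formula it suffices to bound the slopes at a place $w$ of $D_{k_n}$. Let $m$ be its multiplicity and $\mathsf F$ the completion. Then $\pi_w$ has a vector fixed by the principal congruence subgroup $J\subset G(\mathfrak o)$ of level $m$. For $j\ge m$, the Cartan decomposition shows that $\alpha_j$ fixes every double coset of $J$. Therefore $\pi_w\circ\alpha_j\simeq\pi_w$.

By \cite[Th\'eor\`eme 0.1]{GL}, the semisimplified restriction of $\sigma_\pi$ at $w$ depends only on the local field and on $\pi_w$, and not on the global field. It is therefore fixed by $\alpha_j$ up to conjugacy. Let $V$ be the part of the corresponding representation on $W$ with the largest slope $\mathsf s$, and let $N=\dim V$. Then $\alpha_j$ fixes the class of $V$.

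Suppose $\mathsf s\ge2B(N)$. A nonzero differential $\omega$ defines an additive character $\psi_\omega$ through the residue. By Deligne--Henniart \cite[Th\'eor\`eme 4.6]{DH}, there is $\gamma_\omega\in\mathsf F^\times$ with
\[
\varepsilon(V\otimes\chi,\psi_\omega)=\chi(\gamma_\omega)\,\varepsilon(V,\psi_\omega)
\]
for every character $\chi$ of slope $<\mathsf s/2$. This determines $\gamma_\omega$ modulo $1+t^{B(N)}\mathfrak o$, and $\gamma_{c\omega}=c^N\gamma_\omega$ to the same accuracy. So $\gamma_\omega^{-1}\omega^{\otimes N}$, modulo $1+t^{B(N)}\mathfrak o$, depends only on $V$. It is then fixed by $\alpha_m$ and $\alpha_{m+1}$, against Lemma~\ref{l:diff}. Hence $\mathsf s<4(m+2)\dim W$.
\end{proof}

\section{Geometric setup}

From now on $p>2$ and the datum is geometrically supercuspidal at a place $u$. In particular $U$ is affine.

\subsection{Twisted sheaves}
The sheaf $\cL$ has finite order \cite[\S2.4]{ST}. It defines a connected central extension $\widetilde H$ of $H$ by a finite cyclic group $C$. Put
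\[
Y=[\Bun_{G(D)}/\widetilde H],\qquad d=\dim Y=(g-1+\deg D)\dim G-\dim H .
\]
The components $Y_c$ of $Y$ are indexed by the characters $c$ of the center of $\hG$. The group $C$ acts on every sheaf on $Y$. There is a faithful character $\zeta$ of $C$ such that the sheaves with character $\zeta$ are the $(H,\cL)$-equivariant sheaves on $\Bun_{G(D)}$, with trace functions in $\cH_n$.

The following is what we use from \cite[Lemmas 8.3 and 8.9, Corollary 10.3]{ST}. The complex in (i) pulls back, up to shift and twist, to the Hecke complex $K_0$ of that paper.

\begin{theorem}[Sawin--Templier]\label{t:ST}\leavevmode
\begin{enumerate}[(i)]
\item Let $\Delta$ be the diagonal of $Y$. The $\zeta$-part of $\Delta_!\Ql[d](d/2)$ is perverse and pure of weight $0$. Its stalks vanish outside $Y^\circ\times Y^\circ$, where $Y^\circ$ is the preimage of a quasicompact open substack $\Bun_G^\circ\subset\Bun_G$.
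\item For a fixed closed point $v\in U$ and an irreducible $W$, we have $\prod_{w\mid v}|\tr(\Frob_w|W_\pi)|^2\ll q^{nd}$ for all $\pi\in\cV_n$.
\end{enumerate}
\end{theorem}

We enlarge $Y^\circ$ to meet every component. For a geometric point $y\notin Y^\circ$, part (i) says that $H_c^*(\Aut y)$ has no $\zeta$-part. In top degree, this means that $\zeta$ occurs in no representation of $\pi_0(\Aut y)$. So every sheaf with character $\zeta$ vanishes outside $Y^\circ$.

For a stack $S$ of finite type with affine stabilizers, let $\cD(S)$ be the category of complexes on $Y\times S$ with character $\zeta$. By the last paragraph we may compute on $Y^\circ\times S$, where Lemma~\ref{l:orth} applies. Trace functions lie in $\cH_n\otimes L^2(S(k_n))$, and any function $\varphi$ of the Hecke eigenvalues acts on the first factor. We write $\e$ for the indicator function of the dense forms.

Let $\one\in\cD(Y_0^\circ)$ be the restriction of the complex in (i) to $Y\times Y_0^\circ$. It is supported on $Y_0\times Y_0^\circ$. Let $\mathsf p_c$ be the projector onto the functions in $\cH_n$ supported on $Y_c$. Then $t_\one$ is $\pm q^{-nd/2}$ times the kernel of $\mathsf p_0$, so
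\begin{equation}\label{HS}
\langle\varphi t_\one,t_\one\rangle=q^{-nd}\tr(\varphi\,\mathsf p_0|\cH_n).
\end{equation}

\subsection{Hecke functors}
For a finite set $I$ and a representation $W$ of $\hG^I$, let $\T_W:\cD(S)\to\cD(U^I\times S)$ be the Hecke functor. We normalize the Satake sheaf to be perverse of weight $0$ on each fiber over $U^I$. Let $\T_{W,x}$ be the fiber at $x\in U^I(\bar k)$, and let $\pr$ be the projection that forgets $U^I$. We use the following standard consequences of the geometric Satake equivalence \cite{MV}, \cite[\S1]{VL}.

\begin{itemize}
\item $\T_W$ is functorial in $W$, and $\T_W\T_{W'}\simeq\T_{W\boxtimes W'}$. Pulling back along a diagonal or a permutation of $U^I$ corresponds to restricting $W$. These isomorphisms are compatible with one another.
\item $\T_W=\widetilde\T_W\pr^*$, where $W\mapsto\widetilde\T_W$ is a monoidal action on $\cD(U^I\times S)$. Hence $\widetilde\T_{W^*}$ is adjoint to $\widetilde\T_W$ on both sides, and likewise for the fibers.
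\item $\T_W$ commutes with $*$-pullback, $!$-pushforward and tensor products in the variable $S$.
\item $\T_{W,x}$ and $\T_W[|I|](|I|/2)$ preserve weights and commute with Verdier duality.
\item For irreducible $W$, the functor $\T_W$ translates the components $Y_c$ by the character of the diagonally embedded center on $W$.
\end{itemize}

Put
\[
s_{W,j}(\pi)=\sum_{x\in U(k_{nj})}\tr(\Frob_x|W_\pi)
=\tr(\Frob_{k_n}^j|H^2_c(U_{\bar k},W_\pi))-\tr(\Frob_{k_n}^j|H^1_c(U_{\bar k},W_\pi)).
\]
Taking adjoints of Hecke operators gives $s_{W^*,j}=\overline{s_{W,j}}$. Let $W=\boxtimes W_i$, and let $\tau$ be a permutation of $I$ with $W_{\tau(i)}=W_i$. The trace function of $\tau\circ\Frob$ on $\pr_!\T_WK$ is
\begin{equation}\label{cycles}
\prod_{\text{cycles $o$ of $\tau$}}s_{W_o,|o|}\cdot t_K .
\end{equation}
Indeed, by the Lefschetz formula a cycle of length $j$ gives a sum over $x\in U(k_{nj})$. The term of $x$ is the Hecke operator, at the place $w$ below $x$, attached to the class function $y\mapsto\tr(y^{j/\deg w}|W_o)$. The Satake sheaf of highest weight $\lambda$ also contributes a sign $(-1)^{\langle2\rho,\lambda\rangle}$ for each element of $I$. This sign depends only on the change of component. We absorb it by multiplying all trace functions on $Y_c$ by $(-1)^{\langle2\rho,c\rangle}$.

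\subsection{Exactness}

\begin{lemma}\label{l:eps}
For $w$ above a fixed closed point $v\in U$, we have $\tr(\Frob_w|W_\pi)\ll_\epsilon q^{n\epsilon}$. The sheaf $W_\pi$ is a sum of pure sheaves whose weights tend to $0$ as $n\to\infty$, uniformly in $\pi$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{t:ST}(ii) over the extension of $k$ of degree $\gcd(n,\deg v)$, so that the product has one factor. Applied to the constituents of $W^{\otimes j}$, it gives the bound $O_j(q^{nd/2j})$. Using exterior powers of $W$ and $W^*$, the eigenvalues of $\Frob_w$ and their inverses are $O_\epsilon(q^{n\epsilon})$. Finally, an irreducible lisse sheaf is pure of some real weight, with respect to our embedding, by \cite[VII.6]{LL}.
\end{proof}

\begin{proposition}\label{p:exact}
The functors $\T_{W,x}$ and $\T_W[|I|]$ are exact for the perverse $t$-structure.
\end{proposition}

\begin{proof}
It suffices to treat $|I|=1$ and a perverse sheaf $P$ that is pure of weight $0$. The complex $K=\T_{W,x}P$ is pure of weight $0$. If $i$ is its top perverse degree, then $\limsup q^{-ni/2}\|t_K\|>0$ by Lemma~\ref{l:orth}. But $\|t_K\|\ll_\epsilon q^{n\epsilon}$ by Lemma~\ref{l:eps}, so $i\le0$. As this holds for every $x$, the complex $\T_WP[1]$ also lies in perverse degrees $\le0$. The opposite bounds follow by duality, because $(D,H,\cL^{-1})$ is geometrically supercuspidal too.
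\end{proof}

\section{Special sheaves and amplification}\label{s:special}

\begin{definition}
Let $W$ be a nontrivial irreducible representation of $\hG$. A simple perverse sheaf $P\in\cD(S)$ is \emph{$W$-special} if $\pr^*P[1]$ is a constituent of $\T_WP'[1]$ for some perverse $P'\in\cD(S)$. It is \emph{special} if it is $W$-special for some $W$, and \emph{ordinary} otherwise.
\end{definition}

By exactness we may take $P'$ simple, hence pure. Then $\pr^*P$ is a summand of $\T_WP'$.

\begin{lemma}\label{l:closed}
If $P$ is $W$-special, so are all constituents of $\T_{W',x}P$ and of $\pr_!\T_{W'}P$, for any $W'$.
\end{lemma}

\begin{proof}
Let $\Phi$ be either functor. It commutes with $\pr^*$ and $\T_W$, so $\pr^*\Phi P$ is a summand of $\T_W\Phi P'$. Now take perverse cohomology and use Proposition~\ref{p:exact}.
\end{proof}

Let $\nu_W(\pi)$ be the dimension of the invariants of the geometric monodromy on $W_\pi$. This monodromy group is reductive, so $\nu_W=\nu_{W^*}$. Let $\e_W$ be the indicator function of $\nu_W=0$.

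\begin{theorem}\label{t:dich}
Let $P\in\cD(S)$ be simple, perverse and pure of weight $0$.
\begin{enumerate}[(i)]
\item If $P$ is not $W$-special, then $\|t_P-\e_Wt_P\|\to0$.
\item If $P$ is $W$-special, then $\|\e_Wt_P\|\ll_Aq^{-nA}$ for every $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: operators that detect $\nu_W$.} Let $\Phi_{W,j}K$ be the sign-isotypic part of $\pr_!\T_{W^{\boxtimes j}}K[2j](j)$. By \eqref{cycles}, this functor multiplies trace functions by $\varphi_{W,j}$, where
\[
\sum_j\varphi_{W,j}(\pi)z^j=\frac{\det(1+zq^{-n}\Frob_{k_n}|H^2_c(U_{\bar k},W_\pi))}{\det(1+zq^{-n}\Frob_{k_n}|H^1_c(U_{\bar k},W_\pi))}.
\]
Put $\Psi_j=\Phi_{W,j}\Phi_{W^*,j}$. It multiplies trace functions by $\psi_j=\varphi_{W,j}\varphi_{W^*,j}=|\varphi_{W,j}|^2$.

By Proposition~\ref{p:cond}, Lemma~\ref{l:eps} and \cite{WeilII}, the operator $q^{-n}\Frob_{k_n}$ has boundedly many eigenvalues on $H^1_c$, of size at most $q^{-n/2+o(n)}$. On $H^2_c$ it has $\nu_W(\pi)$ eigenvalues, of size $q^{o(n)}$, and those for $W^*$ are their inverses. Hence for $j\ge1$,
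\begin{equation}\label{detect}
\psi_j(\pi)=\begin{cases}O(q^{-n/3})&\text{if }\nu_W(\pi)<j,\\ 1+O(q^{-n/3})&\text{if }\nu_W(\pi)=j.\end{cases}
\end{equation}

By Proposition~\ref{p:exact} and \cite[4.2.4]{BBD}, the complex $\Psi_jP$ lies in perverse degrees $\le0$. It has weights $\le0$. Up to shift, $\pr^*\pH^0(\Psi_jP)$ is a quotient of the pure perverse sheaf $\T_{W^{\boxtimes j}\boxtimes W^{*\boxtimes j}}P[2j]$ \cite[4.2.6]{BBD}. So $\pH^0(\Psi_jP)$ is pure of weight $0$, and the other perverse cohomology sheaves have negative weights. The same reasoning applies to $\Phi_{W,j}P$ and to $\Psi_j^2P$.

In particular $\|\psi_j^2t_P\|\ll1$. For any indicator function $\mathsf f$ on $\cV_n$, Cauchy--Schwarz gives
\begin{equation}\label{CS}
\|\psi_j\mathsf ft_P\|^2\le\|\psi_j^2t_P\|\,\|\mathsf ft_P\|\ll\|\mathsf ft_P\|.
\end{equation}

\emph{Step 2: the dichotomy.} Let $\mathsf f_j$ be the indicator function of $\nu_W=j$. Take the largest $j$ with $\mathsf f_jt_P\not\to0$.

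Suppose $j\ge1$. By \eqref{detect} and \eqref{CS}, the trace function of $\pH^0(\Psi_jP)$ is $\mathsf f_jt_P+o(1)$. Lemma~\ref{l:orth}(iii) gives $\pH^0(\Psi_jP)\simeq P$, with equal trace functions. Thus $\pr^*P$ is a summand of $\T_{W^{\boxtimes j}\boxtimes W^{*\boxtimes j}}P$. Fixing all coordinates of $U^{2j}$ except the first, we see that $P$ is $W$-special.

Suppose $j=0$. Then $t_P-\e_Wt_P\to0$. By \eqref{detect} and \eqref{CS} we get $\psi_1t_P\to0$, and so $\overline{\varphi_{W,1}}\,t_P\to0$. For every perverse $P'$ that is pure of weight $0$, it follows that $\langle\varphi_{W,1}t_{P'},t_P\rangle\to0$. So $P$ is not a summand of $\pH^0(\Phi_{W,1}P')$. The pullback of this sheaf is the largest quotient of $\T_WP'$ that is constant along $U$. Hence $P$ is not $W$-special.

Thus $P$ is $W$-special exactly when $j\ge1$, and (i) follows.

\emph{Step 3: amplification.} Let $P$ be $W$-special, with $j\ge1$ as above. By Step 2, \eqref{expand} and Lemma~\ref{l:closed},
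\[
t_P=\psi_jt_P+\sum\nolimits_{P'}c_{P'}(n)\,t_{P'},\qquad c_{P'}(n)\ll q^{-n/2},
\]
where $P'$ runs over finitely many $W$-special sheaves of weight $0$. Applying $\e_W$ and \eqref{detect},
\[
\|\e_Wt_P\|\ll q^{-n/3}\Bigl(\|\e_Wt_P\|+\sum\nolimits_{P'}\|\e_Wt_{P'}\|\Bigr).
\]
So if the bound in (ii) holds with exponent $A$ for all $W$-special sheaves, then it holds with exponent $A+\frac13$ for all of them. It holds with $A=0$.
\end{proof}

The constants grow at each step of this induction, but they remain independent of $n$. Combining the theorem with Lemma~\ref{l:test}, we obtain:

\begin{corollary}\label{c:dich}
If $P$ is ordinary then $\|t_P-\e t_P\|\to0$. If $P$ is special then $\|\e t_P\|\ll_Aq^{-nA}$ for every $A$.
\end{corollary}

\section{Moments in the family}\label{s:moments}

\subsection{The trace formula}
Let $a_\lambda$ be the spherical function whose Satake transform is the character of highest weight $\lambda$. By the Kato--Lusztig formula it is bounded independently of the size $q_w$ of the residue field, and $a_\lambda(1)\ll q_w^{-1}$ for $\lambda\ne0$.

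Let $T$ be the Hecke operator of $a=\prod_wa_{\lambda_w}$, where $w$ runs over the places of $U_{k_n}$ and almost all $\lambda_w$ are zero. Its \emph{size} is $\sum_w\deg(w)\langle2\rho,\lambda_w\rangle$, with degrees taken over $k_n$. Put $\Pl(T)=\prod_wa_{\lambda_w}(1)$, and extend $\Pl$ linearly.

\begin{proposition}\label{p:planch}
Fix $B$. If the level is large in terms of $G$, $g$ and $B$, then for all $T$ of size at most $B$,
\[
\tr(T\mathsf p_c|\cH_n)=v_c(n)\bigl(\Pl(T)+O(q^{-nB})\bigr),
\]
where $v_c(n)\sim q^{nd}$ does not depend on $T$.
\end{proposition}

\begin{proof}
In this proof, $C_0$ and $c_0$ denote positive constants that depend only on $G$, $g$ and $B$. Summing the kernel \cite[\S9.1]{ST} over the diagonal gives
\[
\tr(T\mathsf p_c)=\sum_\alpha\frac1{|\Aut\alpha|}\sum_\gamma a(\gamma)\sum_\tau\chi_n(\tau\gamma\tau^{-1})^{\pm1},
\]
with a fixed sign in the exponent. Here $\alpha$ runs over the $k_n$-points of the component $c$ of $\Bun_G^\circ$, and $\gamma$ over the generic automorphisms of $\alpha$ that are regular along $D$. The last sum is over trivializations $\tau$ of $\alpha|_D$, modulo $H(k_n)$, with $\tau\gamma\tau^{-1}\in H(k_n)$.

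The terms $\gamma=1$ give $v_c(n)\Pl(T)$, and $v_c(n)\sim q^{nd}$ by Lang--Weil. Let $f(\gamma)$ be the proportion of trivializations with $\tau\gamma\tau^{-1}\in H(k_n)$, and let $E,\mathbf Q$ be as in \S\ref{sub:families}. It suffices to prove
\begin{equation}\label{error}
\sum_\alpha\frac1{|\Aut\alpha|}\sum_{\gamma\ne1,\ a(\gamma)\ne0}f(\gamma)\ll q^{n(C_0-c_0\deg E)}.
\end{equation}

\emph{Counting pairs $(\alpha,\gamma)$.} By \cite[Lemma 8.7]{ST}, each $\alpha$ has a reduction to a Borel subgroup $\mathbf B$ whose degree $\mu$ satisfies $\langle\beta,\mu\rangle\ge-2g$ for all simple roots $\beta$. Choose one, and put $\|\mu\|=\max_\beta|\langle\beta,\mu\rangle|$. Only finitely many $\mu$ occur, since $\Bun_G^\circ$ is quasicompact. The stack of $\mathbf B$-bundles of degree $\mu$ has dimension $(g-1)\dim\mathbf B-\langle2\rho,\mu\rangle$.

For $0\le E'\le E_{k_n}$, let $\Aut_{E'}\alpha$ be the group of automorphisms that are trivial on $E'$. It has boundedly many components, and its dimension is at most
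\[
h^0(\operatorname{ad}\alpha(-E'))\le C_0+\sum_{\beta>0}\max(\langle\beta,\mu\rangle-\deg E',0).
\]
There are $O(q^{nB})$ modifications of $\alpha$ allowed by $a$. Two elements $\gamma$ that give the same modification and agree on $E'$ differ by an element of $\Aut_{E'}\alpha$. Consider the pairs $(\alpha,\gamma)$ with $a(\gamma)\neq0$, with given $\mu$, and with $\gamma|_{E'}$ equal to a given central element. By the above, their number, weighted by $1/|\Aut\alpha|$, is
\begin{equation}\label{pairs}
\ll q^{n(C_0-\min(\|\mu\|,\deg E'))}.
\end{equation}

Let $\mathbf Z$ be the kernel of the action of $G$ on $G/\mathbf Q$. It is a finite normal subgroup scheme. Let $E_\gamma$ be the largest subdivisor of $E_{k_n}$ on which $\gamma$ lies in $\mathbf Z$.

\emph{Terms with $\deg E_\gamma\le\frac12\deg E$.} Let $w$ have multiplicities $m_w$ in $E$ and $j_w<m_w$ in $E_\gamma$. One of a fixed set of equations of $\mathbf Q$, evaluated at $\tau\gamma\tau^{-1}$, is then $t^{j_w}$ times a regular function of $\tau$ that is nonzero modulo $t$. Cover $G$ by translates of the big cell. On each, after clearing denominators, this function is a polynomial of bounded degree with a unit coefficient.

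Such a polynomial is divisible by $t^j$ on a set of measure $O(q_w^{-c_0j})$. In one variable this follows by factoring it. In several variables it follows by induction, applying the estimate with $j/2$ to one coefficient. Hence $f(\gamma)\ll\prod_wq_w^{-c_0(m_w-j_w)}\le q^{-nc_0\deg E/2}$. Together with \eqref{pairs} for $E'=0$, this bounds these terms as required.

\emph{Terms with $\deg E_\gamma>\frac12\deg E$.} A fixed power of the nilradical of $\cO(\mathbf Z)$ vanishes. So there is $E'\le E_\gamma$ with $\deg E'\ge c_0\deg E$ on which $\gamma$ factors through $\mathbf Z_{\rm red}$. Thus $\gamma|_{E'}$ is locally constant and central, and there are boundedly many choices for $E'$ and $\gamma|_{E'}$.

Let $e$ be the order of $\mathbf Z(\bar k)$, which is prime to $p$. If $\gamma^e=1$, then $\gamma$ is semisimple with constant eigenvalues, and it is central at one point, so it is central. In that case $f(\gamma)=0$, because $\gamma\ne1$ and $H_u$ is unipotent \cite[Lemma 3.7]{ST}.

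Otherwise, fix a faithful representation $V$ of $G$. Then $\gamma^e-1$ is a nonzero rational section of $\End V(\alpha)$, with at most $C_0$ poles, that vanishes on $E'$. This bundle is filtered by line bundles of degree at most $C_0\|\mu\|$. Hence $\|\mu\|\ge c_0\deg E'-C_0$, and \eqref{pairs} completes the proof of \eqref{error}.
\end{proof}

\subsection{Low moments}
Write $\E$ for the average over $\cV_n$. Let $R'$ consist of the elements of $R$ and their duals. Let $\operatorname{fs}(V)\in\{0,\pm1\}$ be the Frobenius--Schur indicator.

\begin{corollary}\label{c:moments}
Fix $J\ge2$. If the level is large in terms of $G$, $g$, $R$ and $J$, then:
\begin{enumerate}[(i)]
\item $\E[\e]\to1$.
\item For $V_1,\dots,V_j\in R'$ with $j\le J$, the average $\E[\e\prod_i\tr\Theta_{\pi,V_i}]$ tends to the number of partitions of $\{1,\dots,j\}$ into pairs $\{i,i'\}$ with $V_{i'}\simeq V_i^*$.
\item $\E[\e\tr(\Theta_{\pi,V}^2)]\to-\operatorname{fs}(V)$ for $V\in R'$.
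\item The sheaf $\one$ is simple and ordinary, and $\langle\varphi\e t_\one,t_\one\rangle=\E[\varphi\e]+o(1)$ for bounded $\varphi$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $S_{W,j}=-q^{-nj/2}s_{W,j}$ for $W$ nontrivial and irreducible. We use a finite list of monomials in the $S_{W,j}$, depending only on $G$, $R$ and $J$. For these, Proposition~\ref{p:planch} with $B$ large gives $\E=\Pl+o(1)$.

The functional $\Pl$ is multiplicative over distinct places. At one place it is the multiplicity of the trivial representation, up to $O(q_w^{-1})$. Expand $\prod_iS_{V_i,1}$ and group the equal points. Before normalization, a group of one point contributes $O(1)$, and a larger group contributes $O(q^n)$. So only pairs survive, and $\Pl(\prod_iS_{V_i,1})$ tends to the number in (ii). Only $O(q^{nj/2})$ points of $U(k_{nj})$ have degree less than $j$. The same count therefore gives $\Pl(|S_{W,j}|^2)\ll1$ and $\Pl(S_{V,2})\to-\operatorname{fs}(V)$.

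If $\pi$ is not dense, then $\nu_W(\pi)>0$ for some $W\in\mathcal W$. The determinant of $q^{-n}\Frob_{k_n}$ on $H^2_c$ has size $q^{o(n)}$. By Newton's identities, $|S_{W,j}(\pi)|\ge q^{n/3}$ for some $j\le\dim W$, once $n$ is large. So these forms have density $O(q^{-2n/3})$, which proves (i).

By Cauchy--Schwarz, they contribute $o(1)$ to $\E[\prod_iS_{V_i,1}]$ and to $\E[S_{V,2}]$. For dense $\pi$, the sheaf $V_\pi$ is pure of weight $0$ and its $H^2_c$ vanishes. The weight $1$ part of its $H^1_c$ gives $\Theta_{\pi,V}$, and the rest has weights $\le0$. Hence
\begin{equation}\label{STheta}
S_{V,j}(\pi)=\tr(\Theta_{\pi,V}^j)+O(q^{-n/2}).
\end{equation}
This proves (ii) and (iii).

By \eqref{HS} and Proposition~\ref{p:planch}, $\|t_\one\|\to1$, so $\one$ is simple. By (i), $t_\one-\e t_\one\to0$, so $\one$ is ordinary. Given components $c$ and $c'$, choose an irreducible $W$ whose Hecke operators $T_x$, for $x\in U(k_n)$, satisfy $T_x\mathsf p_c=\mathsf p_{c'}T_x$. Then $\tr(\varphi\e T_x^*T_x\mathsf p_c)=\tr(\varphi\e T_x^*T_x\mathsf p_{c'})$. On dense forms the average of $T_x^*T_x$ over $x$ is $1+O(q^{-n/2})$, by \cite{WeilII} and Proposition~\ref{p:cond}. So $\tr(\varphi\e\mathsf p_c)$ is independent of $c$ up to $o(q^{nd})$, and (iv) follows from \eqref{HS}.
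\end{proof}

\section{The tensor category of the family}\label{s:tensor}

In this section we assume the conclusions of Corollary~\ref{c:moments}, and take $S=Y_0^\circ$.

\subsection{Truncated averaging functors}
A \emph{word} is a sequence $a=(V_1,\dots,V_j)$ in $R'$. It acts on $\cD(S)$ by
\[
aK=\pr_!\T_{V_1\boxtimes\dots\boxtimes V_j}K\otimes\bigl(\Ql[1](\tfrac12)\bigr)^{\otimes j}.
\]
Concatenation of words corresponds to composition. Permutations of the letters act by isomorphisms, with the Koszul sign on the last factor.

Let $P$ be perverse. Since $U$ is affine, $aP$ lies in perverse degrees $\ge0$, by Artin's theorem and Proposition~\ref{p:exact}. So $a^0=\pH^0\circ a$ is left exact, and $(ab)^0=a^0b^0$. If $P$ has weights $\le w$, so does $a^0P$.

The constituents of $\pH^i(aP)$ are special for $i>0$. Indeed, for one letter $V$ only $i=1$ occurs, and $\pr^*\pH^1(aP)[1]$ is a quotient of $\T_VP[1]$. The general case follows by induction from Lemma~\ref{l:closed}.

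Let $\cS$ be the category of perverse sheaves in $\cD(S)$ that are pure of weight $0$ and have only ordinary constituents. It is semisimple. For $P\in\cS$, define $\bar aP\in\cS$ by taking the weight $0$ quotient of $a^0P$ and removing its special summands. This is a functor, because all morphisms in $\cS$ have weight zero.

By the preceding remarks and Lemma~\ref{l:closed}, every constituent of the kernel or cokernel of $a^0b^0P\to a^0\bar bP$ is special or has negative weight. So this map induces an isomorphism $\overline{ab}\simeq\bar a\bar b$. By naturality, these isomorphisms are associative and compatible with permutations. We write $s:\bar a\bar b\simeq\bar b\bar a$ for the exchange of two words.

Let $\xi$ be a tuple of partitions indexed by $R'$. Young symmetrizers cut out a summand $\xi$ of a word, and hence a functor $\bar\xi$. For dense $\pi$, let $\chi_\xi(\pi)$ be the corresponding product of Schur polynomials in the eigenvalues of the $\Theta_{\pi,V}$. It is bounded, by Proposition~\ref{p:cond}.

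\begin{lemma}\label{l:num}
For $P\in\cS$ we have $t_{\bar\xi P}=\chi_\xi\,\e t_P+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{cycles} and \eqref{STheta}, $\e t_{\xi P}=\chi_\xi\e t_P+O(q^{-n/2})$. The difference $t_{\xi P}-t_{\bar\xi P}$ comes from ordinary constituents of negative weight, and from special constituents of arbitrary weight. After applying $\e$, both contributions tend to $0$, by \eqref{expand} and Corollary~\ref{c:dich}. The same corollary gives $t_{\bar\xi P}-\e t_{\bar\xi P}\to0$.
\end{proof}

Let $\cS_1\subset\cS$ consist of the sums of summands of the objects $\bar b\one$. Write $M_V$ for the functor $\bar a$ of the one-letter word $a=(V)$.

\begin{lemma}\label{l:degree}
For $V\in R'$ there is $N=N_V\ge1$ such that $L(s,\pi,V)$ has degree $N$ for a proportion of $\pi$ tending to $1$. We have $(\Lambda^{N+1}M_V)\one=0$, and $\delta\one\simeq\one$ for $\delta=\Lambda^NM_V\circ\Lambda^NM_{V^*}$. The functor $M_V$ is faithful on $\cS_1$.
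\end{lemma}

\begin{proof}
The degrees are bounded. Let $N$ be the largest degree whose density among the dense forms does not tend to $0$. The second moment shows that $N\ge1$. By Lemma~\ref{l:num} and Corollary~\ref{c:moments}(iv), the trace function of $(\Lambda^{N+1}M_V)\one$ tends to $0$, so this sheaf vanishes.

The function $\chi_\delta=|\tr\Lambda^N\Theta_{\pi,V}|^2$ is $1$ in degree $N$ and $0$ in smaller degrees. So $t_{\delta\one}=\mathsf ft_\one+o(1)$, where $\mathsf f$ is the indicator function of the dense forms of degree $N$. Lemma~\ref{l:orth}(iii) gives $\delta\one\simeq\one$ and $\E[\mathsf f]\to1$.

Suppose that $M_VP=0$ for a simple summand $P$ of $\bar b\one$. Then $\delta P=0$. As $\chi_\delta$ is real,
\[
\langle t_{\delta\bar b\one},t_P\rangle=\langle t_{\bar b\one},t_{\delta P}\rangle+o(1)\to0.
\]
This contradicts $\delta\bar b\one\simeq\bar b\delta\one\simeq\bar b\one$.
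\end{proof}

\subsection{Commutativity}

\begin{lemma}\label{l:ff}
Let $W$ be an irreducible representation of $\hG^I$, and let $P\in\cD(S)$ be perverse. Then $\T_W$ induces a bijection $\Hom(P,\one)\to\Hom(\T_WP,\T_W\one)$.
\end{lemma}

\begin{proof}
By adjunction, the target is $\Hom(\pr^*P,\T_{W^*\otimes W}\one)$. The trivial summand of $W^*\otimes W$ contributes $\Hom(P,\one)$, by \cite[4.2.5]{BBD}.

Suppose that a nontrivial irreducible summand $W'$ contributes. Then $\pr^*P'$ is a summand of $\T_{W'}\one$ for some constituent $P'$ of $P$. Fix all coordinates of $U^I$ except one at which $W'$ is nontrivial. This shows that $P'$ is special. Fixing all coordinates and using adjunction, we get a nonzero map $\T_{W'^*,x}P'\to\one$. By Lemma~\ref{l:closed}, $\one$ is special, a contradiction.
\end{proof}

\begin{proposition}\label{p:central}
For every word $a$ and every $f:\bar a\one\to\one$, there is a natural transformation $\bar\eta:\bar a\to\mathrm{id}$ on $\cS_1$ with $\bar\eta_{\bar b\one}=\bar b(f)\circ s$ for all words $b$.
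\end{proposition}

\begin{proof}
\emph{Step 1: lifting $f$.} Let $z:a^0\one\to\one$ be the morphism of weight zero induced by $f$. The obstruction to extending $z$ to $a\one$ lies in $\Hom({}^p\tau_{>0}a\one,\one[1])$. This group has weights $\ge1$ by Lemma~\ref{l:orth}(ii), so the obstruction vanishes. Choose an extension $\tilde f:a\one\to\one$ of weight zero.

Let $K\in\cD(S')$ be supported on $Y_0\times S'$, for any $S'$. Write $*$ for $!$-convolution over $Y_0^\circ$, normalized so that $\one*K\simeq K$. Then $(a\one)*K\simeq aK$. So any morphism $\phi:a\one\to\one$ defines morphisms $\eta_K=\phi*K:aK\to K$. These are natural in $K$. They commute with shifts, and with pullback and $!$-pushforward in $S'$.

Since $\one$ is also a right unit, $\phi\mapsto\eta_\one$ is a Frobenius-equivariant bijection of $\Hom(a\one,\one)$. Choose $\phi$ with $\eta_\one=\tilde f$. Then every $\eta_K$ has weight zero.

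\emph{Step 2: moving the modifications.} Call an irreducible representation $W$ of $\hG^I$ \emph{neutral} if the diagonally embedded center acts trivially on it. Then $\T_W\one$ is supported on $Y_0$, and we can form
\[
\T_W(a^0\one)\longrightarrow\T_W(a\one)\simeq a(\T_W\one)\overset{\eta}\longrightarrow\T_W\one .
\]
By Lemma~\ref{l:ff}, this composite is $\T_W(z_W)$ for a unique $z_W:a^0\one\to\one$. We claim that $z_W=z$.

This holds if $W$ is trivial, because $\eta$ commutes with $\pr^*$. Restricting to the diagonal of $U^I$ shows that $z_W=z_V$ for every irreducible summand $V$ of the restriction of $W$ to the diagonal $\hG$. Such a $V$ has trivial central character, so $0$ is one of its weights. Hence $V$ occurs in $V'\otimes V'^*$ for any irreducible $V'$ with sufficiently dominant highest weight. The trivial representation occurs there too. Therefore $z_V=z_{V'\boxtimes V'^*}=z$.

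\emph{Step 3: neutral words.} For $P\in\cS$ supported on $Y_0$, the map $\pH^0(\eta_P):a^0P\to P$ has weight zero and an ordinary target. So it factors through a map $\bar\eta_P:\bar aP\to P$, natural in $P$.

Let $b$ be a word whose representation is neutral. Push the identity of Step 2 forward along $\pr$ and take $\pH^0$. This shows that $\pH^0(\eta_{b^0\one})$ is the composite of $a^0b^0\one\simeq b^0a^0\one$ with $b^0(z)$. Now use naturality for $b^0\one\to\bar b\one$, and the surjectivity of $a^0b^0\one\to\bar a\bar b\one$. We get $\bar\eta_{\bar b\one}=\bar b(f)\circ s$.

\emph{Step 4: all words.} Define $\bar\eta_{\bar b\one}$ by this formula for every $b$. We must check that these maps commute with every morphism $\bar b\one\to\bar b'\one$. If the morphism is nonzero, then $b$ and $b'$ have the same central character. Choose a word $c$ such that $cb$ and $cb'$ are neutral. By the formula, $\bar c(\bar\eta_{\bar b\one})=\bar\eta_{\bar c\bar b\one}\circ s$. So Step 3 shows that the square in question commutes after applying $\bar c$. This functor is faithful by Lemma~\ref{l:degree}.
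\end{proof}

\subsection{The monodromy group}
For $\pi\in\cV_n^\natural$, put $\Theta_\pi=(\Theta_{\pi,r})_{r\in R}$. Write $\E^\natural$ for the average over $\cV_n^\natural$.

\begin{theorem}\label{t:group}
There are a reductive subgroup $\Gamma$ of $\prod_{r\in R}\GL(N_r)$, and an element $h$ of its normalizer, such that for every algebraic representation $\xi$ of $\prod_r\GL(N_r)$,
\begin{equation}\label{equi}
\E^\natural[\tr\xi(\Theta_\pi)]=\tr(h^n|\xi^\Gamma)+o(1).
\end{equation}
The eigenvalues of $h$ on $\xi^\Gamma$ have absolute value $1$.
\end{theorem}

\begin{proof}
Consider the category whose objects are words, and whose morphisms $a\to a'$ are the natural transformations $\bar a\to\bar a'$ on $\cS_1$ that commute, through $s$, with every functor $\bar c$. Permutations have this property, and so do the transformations of Proposition~\ref{p:central}. Concatenation and $s$ make this a symmetric monoidal category. Let $\cT$ be obtained from it by adding direct sums and summands. It acts on $\cS_1$.

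Evaluation at $\one$ is a functor $\cT\to\cS_1$. It is faithful, because the value of a morphism at $\one$ determines its value at each $\bar c\one$. By Proposition~\ref{p:central}, it is bijective on morphisms to the unit object.

By faithfulness, $\Lambda^{N+1}M_V=0$ in $\cT$, where $N=N_V$. The isomorphism $\delta\one\simeq\one$ comes from a morphism of $\cT$, which is invertible at every $\bar b\one$. Hence $\Lambda^NM_V$ is an invertible object. By Schur--Weyl duality, $M_V$ is the image of the standard representation under a symmetric monoidal functor from the polynomial representations of $\GL(N)$. It follows that $\Lambda^{N-1}M_V\otimes(\Lambda^NM_V)^{-1}$ is a dual of $M_V$. So $\cT$ is rigid, and for all objects $a,b$,
\[
\Hom_\cT(a,b)=\Hom_\cT(b^\vee a,\mathrm{id})=\Hom(b^\vee a\one,\one)=\Hom(a\one,b\one).
\]
Thus $\cT\to\cS_1$ is an equivalence.

So $\cT$ is semisimple, its unit is simple, and each of its objects is killed by an exterior power. It is generated by finitely many objects. By \cite[7.1 and 6.20]{De90} it has a fiber functor $\omega$ over $\Ql$, and $\dim\omega(M_V)=N_V$. Let $\Gamma$ be the image of its Tannakian group in $\prod_{r\in R}\GL(\omega(M_r))$.

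The functors $\bar a$, the permutations and $\one$ are defined over $k$. So Frobenius acts on the spaces $\Hom(\bar a\one,\bar b\one)$, compatibly with composition and tensor product. This gives a tensor autoequivalence of $\cT$ that fixes the words. Any two fiber functors over $\Ql$ are isomorphic, so Frobenius acts on these spaces as conjugation by one element of $\prod_V\GL(\omega(M_V))$. Let $h$ be its projection to the factors in $R$.

Now let $\xi,\xi'$ be polynomial representations. By Corollary~\ref{c:moments}(iv) and Lemmas \ref{l:degree}, \ref{l:num} and \ref{l:orth}(i),
\[
\E^\natural[\chi_\xi\overline{\chi_{\xi'}}]=\langle t_{\bar\xi\one},t_{\bar\xi'\one}\rangle+o(1)=\tr(h^n|\Hom_\Gamma(\xi',\xi))+o(1),
\]
and the eigenvalues have absolute value $1$. Taking for $\xi'$ a product of powers of determinants gives \eqref{equi}.
\end{proof}

\section{Proof of the main theorem}

We use the following case of the theorem of Guralnick and Tiep \cite[Theorem 1.4]{GT}. Let $\mathcal G$ be $\GL(M)$, $\mathrm O(M)$ or $\mathrm{Sp}(M)$, with $\dim M\ge9$. If a reductive subgroup of $\mathcal G$ has the same invariants on $\End(M^{\otimes4})$ as $\mathcal G$, then it contains $[\mathcal G,\mathcal G]$. The space of these invariants has dimension $24$ for $\GL(M)$, and $105$ for the other two groups.

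\begin{proof}[Proof of Theorem~\ref{t:main}]
Corollary~\ref{c:moments}(ii) gives $N_r^{2j}\ge j!$ whenever $2j\le J$. With Corollary~\ref{c:moments}(i) and Lemma~\ref{l:degree}, this proves (1). Choose $J\ge8$ so large that $N_r\ge9$, and choose $m_0$ accordingly.

Let $\Gamma$ and $h$ be as in Theorem~\ref{t:group}, and write $M_r$ for the standard representation of $\GL(N_r)$. If the left side of \eqref{equi} converges, then all eigenvalues of $h$ on $\xi^\Gamma$ equal $1$, and the limit is $\dim\xi^\Gamma$. So Corollary~\ref{c:moments} computes the invariants of $\Gamma$ in low degree.

The second moment shows that $M_r$ is irreducible. If $r$ is self-dual, then
\[
\dim(\Lambda^2M_r)^\Gamma=\tfrac12(1+\operatorname{fs}(r)),\qquad\dim(\operatorname{Sym}^2M_r)^\Gamma=\tfrac12(1-\operatorname{fs}(r)).
\]
So $\Gamma$ and $h$ preserve a nondegenerate form on $M_r$. It is alternating if $r$ is orthogonal, and symmetric if $r$ is symplectic. After conjugation, $\Gamma$ and $h$ lie in the complexification $\K_{\mathbb C}$ of $\K$.

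The eighth moment is $24$ if $r$ is not self-dual, and $105$ if it is. By Guralnick--Tiep, the projection of $\Gamma$ to each factor contains the commutator subgroup of that factor. Call the Lie algebra of this subgroup $\mathfrak g_r$. It is simple, so it is the image of exactly one simple ideal of $\operatorname{Lie}\Gamma$.

If two elements $r\ne r'$ gave the same ideal, then $\mathfrak g_r\simeq\mathfrak g_{r'}$ as representations of $\Gamma$. The space $(\End M_r\otimes\End M_{r'})^\Gamma$ would then have dimension at least $2$. But its dimension is $1$ by Corollary~\ref{c:moments}(ii). Hence $\Gamma$ contains $[\K_{\mathbb C},\K_{\mathbb C}]$.

The quotient of $\K_{\mathbb C}$ by its commutator subgroup is diagonalizable, so $\K_0=\Gamma\cap\K$ is Zariski dense in $\Gamma$. The main term of \eqref{equi} is therefore $\int_{\K_0}\tr\xi(xh^n)\,dx$. Every character of $\K$ is a linear combination of restrictions of characters of $\prod_r\GL(N_r)$, so \eqref{equi} holds for all representations of $\K$.

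An irreducible representation of $\K$ with $\Gamma$-invariants is one-dimensional, and its value at $h$ has absolute value $1$. We may therefore replace $h$ by an element of $\K$ that lifts the unitary part of its image in the diagonalizable quotient. The Peter--Weyl theorem now gives (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:zeros}]
The elements of $\K$ for which the conclusion fails form a closed set, which has measure zero in every coset of $[\K,\K]$. Along any subsequence on which $h^n$ converges, the distribution of $\Theta_\pi$ converges to the invariant measure on a coset of $\K_0$. So the proportion of $\pi$ with $\Theta_\pi$ in this closed set tends to $0$.
\end{proof}

\end{document}
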